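# Local Parametrices and Quasiperiodic Alfvén Waves in Ideal Magnetohydrodynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth quasiperiodic solutions of the unforced equations of ideal incompressible magnetohydrodynamics on the two- and three-dimensional torus. The solutions lie near a constant magnetic field with closed field lines. They consist of arbitrarily many interacting Alfvén waves, half of them running in each direction. The system is quasilinear, autonomous and completely resonant, it has two distinct characteristic speeds, and no external parameter is used. The proof has two parts. The first analyzes the equations in Lagrangian coordinates, where the nonlinear frequency shifts can be computed and the linearized operator becomes bounded after a normalization. The second is a multiscale analysis that needs neither reducibility nor self-adjointness. It is based on local right parametrices and on an arithmetic lemma that limits the number of simultaneous resonances along an analytic curve.

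## 1. Introduction

### 1.1. Main Results and Organization of the Paper

Alazard and Shao [1] constructed quasiperiodic solutions of forced quasilinear hyperbolic systems whose principal part is a single transport operator. The frequency in their theorem is an external parameter. This paper treats a physical system with no forcing, no external parameter and two characteristic speeds, namely ideal incompressible magnetohydrodynamics (MHD):

$$
\begin{aligned}
&\partial_tu+u\cdot\nabla u-b\cdot\nabla b+\nabla\pi=0,\\
&\partial_tb+u\cdot\nabla b-b\cdot\nabla u=0,\qquad \operatorname{div}u=\operatorname{div}b=0,\qquad x\in\mathbb T^d .
\end{aligned}\tag{1.1}
$$

We work near $(u,b)=(0,B)$, where $B\in\mathbb Z^d\setminus\{0\}$. Real multiples of such $B$ are covered by scaling.

Let $\nu=2p$ and let $K=(k_1,\dots,k_\nu)$ be a list of wave vectors. Put $Kx=(k_i\cdot x)_i$, $j_i=B\cdot k_i$ and $\mathbf j=(j_i)_i$. The first $p$ waves travel along $B$ and the others along $-B$. Their linear frequencies are therefore
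$$
\bar\omega_i=-j_i\quad(i\le p),\qquad \bar\omega_i=j_i\quad(i>p).
$$
For $\ell=(\ell',\ell'')\in\mathbb Z^p\times\mathbb Z^p$, write $|\ell|=\sum|\ell_i|$ and $k(\ell)=\sum\ell_ik_i$. We call $\ell$ *pure* if exactly one of $\ell',\ell''$ is nonzero, and *mixed* if both are. Let $\Pi_k$ be the orthogonal projection on $k^\perp$, with $\Pi_0=I$.

Given amplitudes $a=(a_i)$ with $a_i\in k_i^\perp$, and a pure $\ell$, set
$$
\Omega_\ell(a)=2\sum_m\bar\omega_m\frac{(k\cdot k_m)(k\cdot a_m)^2}{|k-k_m|^2\,|k+k_m|^2}\;\Pi_kk_m\otimes\Pi_kk_m,\qquad k=k(\ell).\tag{1.2}
$$
The sum is over $m>p$ if $\ell''=0$, and over $m\le p$ if $\ell'=0$. With $e_i$ the standard basis of $\mathbb Z^\nu$, the *amplitude equations* are
$$
\big(\lambda_i-\Omega_{e_i}(a)\big)a_i=0,\qquad 1\le i\le\nu.\tag{1.3}
$$

**Theorem 1.1.** *Fix $d\in\{2,3\}$, $B\in\mathbb Z^d\setminus\{0\}$ and $p\ge1$. There is an open cone $\mathfrak K\subset(\mathbb R^d)^\nu$ of full Lebesgue measure such that, for every $K\in\mathfrak K$ with integer entries, there exist*

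- *a cube $\mathcal U\subset\mathbb R^\nu$ and a real analytic solution $a(\lambda)$, $\lambda\in\mathcal U$, of (1.3) with all $a_i\ne0$;*
- *measurable sets $\mathfrak O_\varepsilon\subset\mathcal U$ with $|\mathcal U\setminus\mathfrak O_\varepsilon|\to0$ as $\varepsilon\to0$,*

*with the following property. For $\lambda\in\mathfrak O_\varepsilon$ the vector $\omega=\bar\omega+\varepsilon^2\lambda$ is Diophantine, and (1.1) has a solution $(u,b)=W(Kx+\omega t)$ with $W\in C^\infty(\mathbb T^\nu)$. In every $C^r$ norm,*
$$
W(\theta)=(0,B)+\varepsilon\sum_{i=1}^\nu\big(\bar\omega_ia_i,\;j_ia_i\big)\cos\theta_i+O(\varepsilon^2).\tag{1.4}
$$

The complement of $\mathfrak K$ is a closed null cone. Hence the admissible $K$ have density one among all lists of integer vectors.

**Corollary 1.2.** *For every $p$, each $C^\infty$ neighborhood of $(0,B)$ contains invariant tori of (1.1) of dimension $2p$, filled with global smooth solutions. If $2p\geq d+2$, these solutions are neither steady nor time periodic in any uniformly moving frame.*

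*Proof.* Choose $K$ such that the numbers $|j_i|$ are nonzero and distinct. The Fourier coefficient at $k_i$ of the velocity component of $W(K\cdot+\varphi)$ is $\frac\varepsilon2\bar\omega_ia_ie^{i\varphi_i}+O(\varepsilon^2)$ in $C^1_\varphi$. So $\varphi\mapsto W(K\cdot+\varphi)$ is an embedding, and its image is the closure of an orbit.

In a frame of velocity $c$ the frequency is $\omega+Kc$. If the motion were periodic there, $\omega\cdot\ell$ would take values in a cyclic group on the lattice $\{\ell:k(\ell)=0\}$. This lattice has rank at least two, so $\omega$ would be resonant. ∎

**Remark 1.3.** For $d=3$ and $p\ge2$, generic wave vectors span $\mathbb R^3$, and the solutions have no direction of translation invariance. The proof uses that the lines of $B$ are closed and that both families contain the same number of waves. We make no claim about the stability of the tori.

The paper has two parts. Part 1 contains the Lagrangian formulation, an approximate solution and the first estimates for the linearized operator. Part 2 is the multiscale analysis. Section 4 sets up the induction, Section 5 counts resonant sites, Section 6 eliminates double resonances, and Section 7 proves Theorem 1.1. Two lemmas on holomorphic functions are given in the appendix.

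### 1.2. Alfvén Wave Collisions and "KAM for PDEs"

Alfvén waves that all travel in one direction solve (1.1) exactly. The nonlinearity acts only through collisions of opposite waves. In the whole space, localized waves separate after colliding, which gives global existence for small data; see Bardos, Sulem and Sulem [3] and He, Xu and Yu [15].

On a torus the collisions never stop. They are regarded as the basic mechanism of the turbulent cascade in a plasma, and Howes and Nielson [16] computed the secular energy transfer caused by two colliding plane waves. Theorem 1.1 shows that suitably corrected superpositions collide forever while all their Sobolev norms stay bounded.

There are elementary solutions of (1.1) in which the opposite waves do not act on each other, for instance waves carried by disjoint flux tubes. These resemble the Euler flows obtained by gluing in [9, 10], which involve no small denominators. In Theorem 1.1 the waves overlap everywhere, and the quasiperiodicity is itself produced by the interaction, since the linear flow is periodic.

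The closest KAM results in several space dimensions are the following.

- Baldi and Montalto [2] treated the forced Euler equations.
- Ciampa, Montalto and Terracina [8] found traveling waves for forced, viscous, non-resistive MHD in two dimensions.
- Feola, Montalto and Terracina [11] constructed unforced three-dimensional gravity water waves, using the depth as a parameter.
- Geng and Zhou [12] constructed unforced Rossby waves, using the deformation radius as a parameter.
- You and Yuan [20] obtained solutions with at most $d$ frequencies for quasilinear Schrödinger equations on $\mathbb T^d$.

The last three works concern dispersive equations. For (1.1), the linear frequencies $\pm B\cdot k$ are integers of infinite multiplicity, and the amplitudes are the only parameters, as in Wang's work [19] on the semilinear Schrödinger equation. To our knowledge, no KAM theorem was available for unforced ideal MHD.

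### 1.3. Straightening Two Vector Fields

In [1] the single transport field is straightened by a paracomposition. The two transport fields $\partial_t+(u\pm b)\cdot\nabla$ of MHD commute, so the classical Lagrangian coordinates [18] straighten both at once.

What remains is a coupling of order zero, whose symbol depends on the direction of $k$. Differences of normal frequencies should therefore be expected to fill intervals, and we do not try to reduce the linearized operator to constant coefficients. We only reduce its transport part, for a frozen direction of $k$ (Lemma 5.3). Parity removes the mean value there, as in the matrix reducibility theorems of [1, 2].

### 1.4. Multiscale Analysis with Local Parametrices

The general plan comes from Bourgain, Goldstein and Schlag [6, 7]: if a box contains few resonant sites, Cartan's lemma controls the inverse on that box. Liu [17] developed this method for non-self-adjoint matrices. Double resonances are removed by resultants, following [13, 14]. The use of one-sided inverses, and the Galerkin scheme with a contraction at each step, are adapted from Berti and Bolle [4].

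The main difficulty specific to (1.1) is the count of resonant sites. When $|k|$ is moderate, double resonances can be excluded one $k$ at a time. When $|k|$ is very large and $d=3$, the direction of $k$ acts as a continuous parameter, and this is no longer possible. We show instead that the resonant sites with $|B\cdot k|$ large lie near an analytic curve of degree $d$ over the variable $1/(B\cdot k)$. Lemma 5.2 then proves that, for most frequencies, *every* such curve passes near only a few sites. Its proof combines an interpolation argument, reminiscent of Bombieri and Pila [5], with an iterated counting argument.

# Part 1. Toolbox for the Lagrangian Equations

## 2. The Lagrangian Equations and Their Formal Solution

### 2.1. Formulation

On functions of $\theta=(\theta',\theta'')\in\mathbb T^\nu$, with $\omega=\bar\omega+\varepsilon^2\lambda$, set
$$
\nabla=\sum_ik_i\partial_{\theta_i},\qquad D_\pm=(\omega\pm\mathbf j)\cdot\partial=\bar D_\pm+\varepsilon^2\lambda\cdot\partial,\qquad\Box=D_+D_-.
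$$
Here $\bar D_+=2\bar\omega''\cdot\partial_{\theta''}$ and $\bar D_-=2\bar\omega'\cdot\partial_{\theta'}$. Let $\mathbb P$ be the Fourier multiplier with symbol $\Pi_{k(\ell)}$. A field $w$ is *solenoidal* if $\mathbb Pw=w$.

For $\xi:\mathbb T^\nu\to\mathbb C^d$, let $F=I+\nabla\xi$, so that $Fw=w+(w\cdot\nabla)\xi$. Define
$$
\mathcal E(\xi)=\mathbb P\big(F^{\mathsf T}\Box\xi\big),\qquad\mathcal F(\xi)=\big(\mathcal E(\xi),\ \det F-1\big).
$$
We always take $\xi$ odd. Then $\mathcal E(\xi)$ is odd and $\det F-1$ is even. The latter is a divergence, so it has no modes with $k(\ell)=0$.

**Lemma 2.1.** *Suppose all $k_i$ belong to a lattice $\kappa\mathbb Z^d$. If $\xi$ is real, smooth and $C^1$ small, and $\mathcal F(\xi)=0$, then*
$$
W=(\omega\cdot\partial\xi,\ B+\mathbf j\cdot\partial\xi)\circ(\mathrm{Id}+K\xi)^{-1}
$$
*gives a solution $W(Kx+\omega t)$ of (1.1).*

*Proof.* The map $X(t,y)=y+\xi(Ky+\omega t)$ is a volume preserving diffeomorphism, with $u\circ X=\partial_tX$ and $b\circ X=B\cdot\nabla_yX$. Hence $u$ and $b$ are divergence free. The operators $\partial_t+u\cdot\nabla$ and $b\cdot\nabla$ become $\partial_t$ and $B\cdot\nabla_y$, and the equation for $b$ holds because these commute. The equation for $u$ says that $F^{\mathsf T}\Box\xi$ is a gradient, which is $\mathcal E(\xi)=0$. ∎

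For a variation $\eta$ of $\xi$, we have $(\nabla\eta)^{\mathsf T}\Box\xi=\nabla(\eta\cdot\Box\xi)-(\Box F)^{\mathsf T}\eta$. With Piola's identity, this gives for any $\xi$
$$
d\mathcal F(\xi)[Fw]=\big(\mathcal Lw,\ \operatorname{div}(w\det F)\big),\qquad\mathcal Lw=\mathbb P\big[F^{\mathsf T}\Box(Fw)-(\Box F)^{\mathsf T}Fw\big].\tag{2.1}
$$
Put $H=F^{\mathsf T}F-I$ and $E_\pm=i\varepsilon^{-2}(D_\pm F)^{\mathsf T}F$. The Leibniz rule gives two further expressions:
$$
\begin{aligned}
\mathcal Lw&=\mathbb P\big[D_-\big(F^{\mathsf T}D_+(Fw)\big)-D_+\big((D_-F)^{\mathsf T}Fw\big)\big]\\
&=\mathbb P\big[\Box(w+Hw)+i\varepsilon^2D_-(E_+w)+i\varepsilon^2D_+(E_-w)\big].
\end{aligned}\tag{2.2}
$$

### 2.2. Nondegenerate Amplitudes

**Definition 2.2.** A solution $(K,a,\lambda)$ of (1.3) is *nondegenerate to order $R$* if:

- (N1) $\mathbf j\cdot\ell\neq0$ for $0<|\ell|\le2R$;
- (N2) the differential of (1.3) with respect to $a\in\prod k_i^\perp$ is invertible;
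- (N3) $\lambda\cdot\ell-\Omega_\ell(a)$ is invertible on $k(\ell)^\perp$ for every pure $\ell$ with $2\le|\ell|\le R$.

**Lemma 2.3.** *For almost every $K$, the system (1.3) has a real solution with all $a_i\ne0$ that is nondegenerate to every order.*

*Proof.* Condition (N1) holds almost everywhere. Let $i^*=p+1$ for $i\le p$, and $i^*=1$ for $i>p$. We look for
$$
a_i=\sqrt{I_i}\,\big(\Pi_{k_i}k_{i^*}+t_i\,k_i\times k_{i^*}\big),
$$
where the terms containing $t_i$ are omitted if $d=2$. After division by $\sqrt{I_i}$, the equations (1.3) are polynomial in $(I,t,\lambda)$.

At $I^0=e_1+e_{p+1}$ they take the form $\lambda_it_i=0$, $\lambda_i=c_i(t)$. If all $c_i(0)\ne0$, the implicit function theorem gives analytic functions $t(I),\lambda(I)$ near $I^0$, with $t(I^0)=0$. When all $I_i>0$, condition (N2) is equivalent to $\det\partial_I\lambda\ne0$.

The numbers $c_i(0)$, and the values at $I^0$ of $\det\partial_I\lambda$ and of the determinants in (N3), are rational functions of $K$. It suffices to show that none of them vanishes identically. Indeed, for almost every $K$ we then have countably many nonzero analytic functions of $I$, and almost every positive $I$ near $I^0$ avoids all their zeros.

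We test these functions on lists $K$ lying in a plane that contains $B$. Then $t\equiv0$. Each $a_i$ equals $\alpha_i$ times the rotation of $k_i$ by a right angle, and $\alpha_i^2$ is a nonzero multiple of $I_i$. The matrix $\Omega_\ell$ vanishes on the normal to the plane. On the in-plane direction of $k(\ell)^\perp$ it acts as the scalar
$$
\sum_m2\bar\omega_m\alpha_m^2\,\frac{\Theta(k(\ell),k_m)}{|k(\ell)|^2},\qquad\Theta(k,q)=\frac{(k\cdot q)(k\wedge q)^4}{|k-q|^2|k+q|^2}.
$$
Thus $\det\partial_I\lambda\ne0$ as soon as the square matrix $(\Theta(k_i,k_m))_{i\le p<m}$ is invertible. For generic $k_m$ the functions $\Theta(\cdot,k_m)$ are linearly independent, because the irreducible polynomial $|k-k_m|^2$ occurs in the reduced denominator of only one of them. The matrix is therefore invertible for generic $k_i$. Clearly $c_i(0)\not\equiv0$ as well.

For (N3) we may assume $\ell''=0$. The function $\phi(k)=\Theta(k,k_{p+1})/|k|^2$ extends to a continuous, bounded, odd and nonzero function on the plane. We must exclude the two identities
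$$
\sum\ell_i\phi(k_i)\equiv\phi\Big(\sum\ell_ik_i\Big),\qquad\sum\ell_i\phi(k_i)\equiv0 .
$$
Take $k_i=\operatorname{sign}(\ell_i)k$. The first identity becomes $|\ell|\phi(k)=\phi(|\ell|k)$, which contradicts boundedness when $|\ell|\ge2$. The second gives $\phi=0$. ∎

### 2.3. The Formal Expansion

For an odd solenoidal trigonometric polynomial $v$, let
$$
\xi(v)=\sum_{n\ge1}\frac1{n!}(v\cdot\nabla)^{n-1}v
$$
be the displacement of its formal time one flow. Then $\det F=1$, and
$$
d\xi(v)\,\dot v=Fw,\qquad w=\dot v+\tfrac12[v,\dot v]+\tfrac16[v,[v,\dot v]]+\cdots,\tag{2.3}
$$
where $[v,\dot v]=v\cdot\nabla\dot v-\dot v\cdot\nabla v$.

Write $v=\varepsilon\big(v'(\theta')+v''(\theta'')\big)+\varepsilon^2c$, where $c$ has only mixed modes, and put
$$
\Psi_\varepsilon(v'+v''+c)=\varepsilon^{-3}\mathcal E(\xi(v))^{\rm pure}+\varepsilon^{-2}\mathcal E(\xi(v))^{\rm mixed}.
$$
Let $\mathcal V_r$ be the space of odd solenoidal fields whose pure modes have length at most $r$ and whose mixed modes have length at most $r+1$.

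**Lemma 2.4.** *The map $\Psi_\varepsilon$ is a formal power series in $\varepsilon$. If $(K,a,\lambda)$ is nondegenerate to order $R$, then $\Psi_0$ has a zero $v_1\in\mathcal V_1$ with pure part $\sum a_i\sin\theta_i$. Moreover $d\Psi_0(v_1)$ is an automorphism of $\mathcal V_r$ for every $r\le R$.*

*Proof.* **Step 1: Structure.** Each monomial of $\mathcal E(\xi(v))$ contains exactly one $D_+$ and one $D_-$. In a monomial that contributes to a mode $(\ell',0)$, one of the following occurs:

$$
\begin{gathered}
D_+\text{ acts as }\varepsilon^2\lambda\cdot\partial,\quad\text{or}\\
\text{the }\theta''\text{-modes of the factors are not all zero but add up to zero.}
\end{gathered}\tag{2.4}
$$

The symmetric statement holds for modes $(0,\ell'')$. So the pure part of $\mathcal E$ is $O(\varepsilon^3)$. The mixed part is $O(\varepsilon^2)$, with leading coefficient $\bar D_+\bar D_-c$ plus a term bilinear in $(v',v'')$. By (N1), this determines $c$.

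After $c$ is eliminated, (2.4) shows that the part of $\Psi_0$ depending only on $\theta'$ equals $\bar D_-\lambda\cdot\partial v'$ plus a term that is linear in $v'$ and quadratic in $v''$. In this term the two factors $v''$ carry opposite modes.

**Step 2: Computation.** Let $v''=\sum_{m>p}a_m\sin\theta_m$. Since the expression we seek is linear in $v'$, it can be computed from $\mathcal L$ at $v=\varepsilon v''$. There $D_-F=O(\varepsilon^3)$. By (2.3), the variation is $w=\varepsilon v'+\varepsilon^2\tilde c+O(\varepsilon^3)$, with $\tilde c=c+\frac12[v'',v']$.

The first line of (2.2) gives $\tilde c=-\mathbb P(v'\cdot\nabla v'')$ at order $\varepsilon^2$. At order $\varepsilon^3$ it gives the pure part
$$
\bar D_-\Big[\lambda\cdot\partial v'+\mathbb P\operatorname{Avg}_{\theta''}\big((\nabla v'')^{\mathsf T}\,\bar D_+(I-\mathbb P)(v'\cdot\nabla v'')\big)\Big].
$$
Consider a mode $v'=\hat v\,e^{i\ell\cdot\theta}$ and put $k=k(\ell)$. The coefficient of the second term in the bracket is
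$$
\sum_{m>p}\sum_\pm\frac{\pm2i\bar\omega_m}{4}\,\frac{(k\cdot a_m)^2}{|k\pm k_m|^2}\,(k_m\cdot\hat v)\,\Pi_kk_m=-i\,\Omega_\ell(a)\hat v .
$$
The bracket is therefore $i(\lambda\cdot\ell-\Omega_\ell(a))\hat v$. The other family is symmetric.

It follows that the reduced equations on the modes $|\ell|=1$ are (1.3). By the last sentence of Step 1, the reduced differential is block diagonal. Up to nonzero factors, its blocks are those of (N2) and (N3). ∎

We use the norms
$$
\|f\|_\beta=\sum_\ell e^{\beta|\ell|^{1/2}}|\hat f(\ell)|,\qquad\|T\|_\beta=\sup_{\tilde\ell}\sum_\ell e^{\beta|\ell-\tilde\ell|^{1/2}}|T(\ell,\tilde\ell)|,\qquad0\le\beta\le2,
$$
for functions, identified with their Fourier coefficients, and for matrices with $d\times d$ entries. Both norms are submultiplicative, and $\|Tf\|_\beta\le\|T\|_\beta\|f\|_\beta$.

Fix $(K_*,a_*,\lambda_*)$ as in Lemma 2.3. By (N2), there are a neighborhood $\mathcal K$ of $K_*$ and a complex polydisc $\mathcal U^c$, of center $\lambda_*$ and radius $2r_*$, on which $a_*$ extends to a solution of (1.3). We choose them so small that this solution is uniformly nondegenerate to order $40$, with all $a_i\neq0$.

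**Lemma 2.5.** *For $(K,\lambda)\in\mathcal K\times\mathcal U^c$ there is an odd function $\xi_0=\sum_{r=1}^{40}\varepsilon^r\xi^{(r)}$ such that*
$$
\xi^{(1)}=\sum a_i\sin\theta_i,\qquad\deg\xi^{(r)}\le r,\qquad\|\mathcal F(\xi_0)\|_2\le\varepsilon^{40}
$$
*for small $\varepsilon$. The coefficients $\xi^{(r)}$ are uniformly bounded, holomorphic in $\lambda$, and real for real $\lambda$.*

*Proof.* We solve $\Psi_\varepsilon\big(\sum_{r\le40}\varepsilon^{r-1}v_r\big)=O(\varepsilon^{40})$ with $v_r\in\mathcal V_r$. For $r\geq2$, the coefficient of $\varepsilon^{r-1}$ is $d\Psi_0(v_1)v_r+f_r$, where $f_r$ depends on the earlier terms.

A monomial of order $\varepsilon^n$ in $\mathcal E$ has modes of length at most $n$. By (2.4), its pure modes have length at most $n-2$. Hence $f_r\in\mathcal V_r$, and Lemma 2.4 provides $v_r$. Take for $\xi_0$ the Taylor polynomial of order $40$ of the resulting series $\xi(v)$. ∎

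## 3. The Linearized Operator

### 3.1. Phases and Normalization

A *phase* is a pair $z=(s,k)\in\mathbb C\times\mathbb R^d$. The group $\mathbb Z^\nu$ acts on phases by
$$
z+\ell=\big(s+\varepsilon^{-2}\omega\cdot\ell,\ k+k(\ell)\big).
$$
Put $\sigma^\pm(z)=s\pm\varepsilon^{-2}B\cdot k$, $\sigma_\ell^\pm=\sigma^\pm(z+\ell)$ and $\Pi_\ell=\Pi_{k+k(\ell)}$. With $h=\ell-\tilde\ell$, define
$$
L(z)(\ell,\tilde\ell)=\sigma_\ell^+\sigma_\ell^-\delta_{\ell\tilde\ell}+\Pi_\ell\big[\sigma_\ell^+\sigma_\ell^-\hat H(h)+\sigma_\ell^-\hat E_+(h)+\sigma_\ell^+\hat E_-(h)\big]\Pi_{\tilde\ell}.\tag{3.1}
$$
For a large constant $A$, fixed below, set
$$
\rho_\ell=\big(A^2+(\sigma_\ell^+)^2\big)^{1/4}\big(A^2+(\sigma_\ell^-)^2\big)^{1/4},\qquad T(z)=\rho^{-1}L(z)\rho^{-1}.
$$
We only use entries between sites where $|\operatorname{Im}\sigma^\pm|\le A/2$. On such sites $\rho$ is holomorphic, and $|\rho|^2$ is comparable to $(A+|\sigma^+|)(A+|\sigma^-|)$.

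The matrix $T(z+\ell)$ is the translate of $T(z)$ by $\ell$. By (2.2),
$$
\mathcal L=-\varepsilon^4\rho\,T(0)\,\rho\quad\text{on solenoidal fields.}\tag{3.2}
$$
The matrix $T(0)$ commutes with $\mathbb P$ and with the reflection $\ell\mapsto-\ell$. It is real when $\lambda$ and $\xi$ are real. **Its row $\ell=0$ vanishes.**

We have $|\rho_\ell/\rho_{\tilde\ell}|\le C\varepsilon^{-2}(1+|h|)$. So two trigonometric polynomials $\xi,\tilde\xi$ of degree at most $N$ and norm at most one give matrices satisfying
$$
\|T-\tilde T\|_\beta\le C\varepsilon^{-4}N^4\|\xi-\tilde\xi\|_\beta .\tag{3.3}
$$

Let $T_0=\Delta+V$ be the matrix of $\xi_0$, where $\Delta=\operatorname{diag}(\sigma^+\sigma^-\rho^{-2})$. Write $w_\pm=A+|\sigma^\pm_\ell|$ and $\tilde w_\pm=A+|\sigma^\pm_{\tilde\ell}|$. Define
$$
\mathsf e_+=\begin{cases}1,&h''=0,\\ \varepsilon^{|h''|-1}\big(\varepsilon+\min(w_+,\tilde w_+)^{-1/2}\big),&h''\ne0,\end{cases}
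$$
and define $\mathsf e_-$ in the same way from $h',w_-,\tilde w_-$.

**Lemma 3.1.** *For small $\varepsilon$, the entries of $V$ with $0<|h|\le40$ are at most $C\mathsf e_+\mathsf e_-$. The remaining entries form a matrix of norm $\|\cdot\|_2\le C\varepsilon$. In particular*
$$\|V\|_2\le C(A^{-1/2}+\varepsilon).$$
*The constant is independent of $A$, of $z$ and of $(K,\lambda)\in\mathcal K\times\mathcal U^c$. The same bounds hold if the projections in (3.1) are omitted.*

*Proof.* By Lemma 2.5, $|\hat H(h)|\le C\varepsilon^{|h|}$ and $|\hat E_\pm(h)|\le C\varepsilon^{|h|-2}$. Also $\hat H(0)=O(\varepsilon^2)$, and $\hat E_\pm(0)=0$ by parity. This settles the cases $h=0$ and $|h|>40$.

Let $0<|h|\le40$. If $h''=0$, then $w_+$ and $\tilde w_+$ are comparable, and the alternative (2.4) improves the bound on $\hat E_+$ to $C\varepsilon^{|h|}$. If $h''\ne0$, then $|\sigma^+_\ell-\sigma^+_{\tilde\ell}|$ is comparable to $\varepsilon^{-2}$ by (N1). In both cases
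$$
\varepsilon^{|h''|}(w_+/\tilde w_+)^{1/2}\le C\mathsf e_+,\qquad|\hat E_+(h)|\,(w_+\tilde w_+)^{-1/2}\le C\varepsilon^{|h'|}\mathsf e_+ .
$$
These inequalities and their analogues for the minus sign bound each of the three terms in the bracket of (3.1), after normalization, by $C\mathsf e_+\mathsf e_-$. ∎

We now fix the constants, in this order.

1. Choose $A\ge48(1+\sup_{\mathcal U^c}|\lambda|)$ so large that $\|V\|_2\le10^{-3}$ for small $\varepsilon$.
2. Choose an integer $R_1\ge10A/r_*$, and put $R=\nu R_1$.
3. Shrink $\mathcal K$, and choose a real cube $\mathcal U$ about $\lambda_*$ of side at most $r_*$, so that the solution is uniformly nondegenerate to order $R$ on $\mathcal K\times\mathcal U$. The polydisc $\mathcal U^c$ is not changed.
4. Fix $K\in\mathcal K$ with all $k_i$ in some lattice $\kappa\mathbb Z^d$.

From now on constants may depend on all these choices. Phases satisfy $k\in\kappa\mathbb Z^d$ and $|\operatorname{Im}s|\le A/3$.

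### 3.2. Resonant Clusters

Let $\delta_0$ be the sequence equal to the identity matrix at $\ell=0$ and to zero elsewhere. If $|\sigma^\pm(z)|\ge A/4$ for both signs, then $g=\Delta^{-1}\delta_0$ satisfies
$$
\|g\|_0\le17,\qquad\|T_0(z)g-\delta_0\|_2\le1/50.\tag{3.4}
$$
The next lemma deals with the other phases.

**Lemma 3.2.** *For each $k$ and each $\lambda\in\mathcal U$, there is a set $Z(k,\lambda)\subset\mathbb C$ of at most $C$ points, with $0\in Z(0,\lambda)$, such that the following holds for $0<\eta\le1$.*

1. *If $\operatorname{dist}(s,Z(k,\lambda))\ge\eta$, there is $g$ supported in $|\ell|\le4$ with*
$$\|g\|_0\le C\eta^{-C},\qquad\|T_0(s,k)g-\delta_0\|_2\le1/50+C\varepsilon\eta^{-C}.$$
2. *Suppose $|\ell_i|\ge R_1$. On any line parallel to $e_i$, the set of $\lambda\in\mathcal U$ for which*
$$\operatorname{dist}\big(Z(k,\lambda)+\varepsilon^{-2}\omega\cdot\ell,\ Z(k+k(\ell),\lambda)\big)\le2\eta$$
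*has length at most $C\eta^{1/C}/|\ell_i|$.*

*Proof.* By (3.4), it is enough to consider $s=\varepsilon^{-2}q+\mu$ with $q=\pm B\cdot k$ and $|\mu|\le A/3$. Then
$$
\sigma_\ell^+=\varepsilon^{-2}X_+(\ell'')+\mu+\lambda\cdot\ell,\qquad\sigma_\ell^-=\varepsilon^{-2}X_-(\ell')+\mu+\lambda\cdot\ell,
$$
where $X_\pm$ are affine functions with values in $\kappa\mathbb Z$. By (N1), each has at most one zero of length at most $3$.

If $X_+$ has a zero of length at most one, let $\mathcal C''\subset\mathbb Z^p$ be the closed unit ball about that zero. Otherwise let $\mathcal C''=\{0\}$. Define $\mathcal C'$ from $X_-$ in the same way, and put $\mathcal C=\mathcal C'\times\mathcal C''$. This set contains $0$.

If a unit step leaves $\mathcal C''$, then $X_+\ne0$ at both of its ends, so $\mathsf e_+=O(\varepsilon)$. Longer steps always have $\mathsf e_+=O(\varepsilon)$. The same holds for $\mathcal C'$. By Lemma 3.1, the entries of $T_0$ from $\mathcal C$ to its complement have norm $O(\varepsilon)$.

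Let $T_{\mathcal C}(\mu)$ be the restriction of $T_0$ to $\mathcal C$. On the circle $|\mu|=A/3$ we have $|\sigma_\ell^\pm|\ge A/4$ throughout $\mathcal C$. Hence $\|T_{\mathcal C}^{-1}\|\le C$ on this circle, for all $\lambda\in\mathcal U^c$. The zeros $\mu_\alpha$ of $\det T_{\mathcal C}$ inside the circle are zeros of a polynomial of bounded degree. Their number does not depend on $\lambda$.

Let $Z(k,\lambda)$ consist of the points $\varepsilon^{-2}q+\mu_\alpha$, for both values of $q$. The vanishing row of $T(0)$ gives $0\in Z(0,\lambda)$. The maximum principle, applied to $\prod(\mu-\mu_\alpha)\,T_{\mathcal C}^{-1}$, proves (1) with $g=T_{\mathcal C}^{-1}\delta_0$.

For (2), let $\tilde q,\tilde\mu_\beta$ be the corresponding data for $k+k(\ell)$. On the complexified line use the coordinate $\zeta=\varepsilon^{-2}(\omega\cdot\ell+q-\tilde q)$, whose slope is $\ell_i$. The condition in (2) says that, for some $q,\tilde q$, a factor of
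$$
\mathcal R(\zeta)=\prod_{\alpha,\beta}(\zeta+\mu_\alpha-\tilde\mu_\beta)
$$
has modulus at most $2\eta$. This forces $|\zeta|\le A$. If it happens at some point of $\mathcal U$, the disc $|\zeta|<8A$ lies in $\mathcal U^c$, by the choice of $R_1$. On this disc $\mathcal R$ is holomorphic and bounded, and $|\mathcal R(A)|\ge1$. Lemma A.1 gives the estimate. ∎

### 3.3. Low Modes

**Lemma 3.3.** *Fix $M\ge R$ and $\gamma>0$, and let $\varepsilon$ be small. For $\lambda\in\mathcal U$ outside a set of measure $\gamma$, there is a real matrix $G_0$ with the following properties. It maps odd solenoidal fields $f$ of degree at most $M$ to such fields of degree at most $M+4$, and*
$$
\|G_0f\|_\beta\le C_{M,\gamma}\|f\|_\beta,\qquad\|T_0(0)G_0f-f\|_\beta\le\tfrac18\|f\|_\beta,\qquad0\le\beta\le2.
$$

*Proof.* It suffices to treat $f$ supported in a pair $\{\pm\ell\}$.

Suppose first that $|\ell|\le R$. Let $S_\varepsilon$ multiply pure modes by $\varepsilon$ and mixed modes by $\varepsilon^2$. On the modes of length between $1$ and $2R$, condition (N1) shows that $\rho S_\varepsilon$ tends to a positive diagonal matrix $\bar\rho$ as $\varepsilon\to0$. The map $\dot v\mapsto w$ of (2.3), conjugated by $S_\varepsilon$, tends to
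$$
\Upsilon\dot v=\dot v+\tfrac12\big[v_1^{\rm pure},\dot v^{\rm pure}\big]^{\rm mixed},
$$
which is an automorphism of $\mathcal V_R$. By (2.1) and (3.2), the restriction of $T_0(0)$ to $\mathcal V_R$ therefore converges to
$$-\bar\rho^{-1}\,d\Psi_0(v_1)\,\Upsilon^{-1}\bar\rho^{-1}.$$
Here the rows of length greater than $2R$ are $O(\varepsilon)$ by Lemma 3.1. The limit is invertible by Lemma 2.4. We define $G_0f$ by applying its inverse to $f$.

Now suppose $R<|\ell|\le M$. Apply Lemma 3.2(2) with $k=0$ and a small $\eta=\eta(M,\gamma)$, recalling that $0\in Z(0,\lambda)$. Outside a set of measure $\gamma$, Lemma 3.2(1) then provides a sequence $g$ at each of the phases $0+\ell$. We may take $g$ real. Set
$$
G_0f=\mathbb P\big(g(\cdot-\ell)-g(-\cdot-\ell)\big)\hat f(\ell).\tag{3.5}
$$
The estimates follow from the symmetries of $T_0(0)$. ∎

# Part 2. Multiscale Analysis

## 4. The Inductive Scheme

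### 4.1. Statement

Let $\tau=\nu+1$ and fix a small $\gamma>0$. We call $\lambda$ *Diophantine* if
$$
|\lambda\cdot\ell+\varepsilon^{-2}q|\ge\gamma|\ell|^{-\tau}\qquad\text{for all }\ell\ne0,\ q\in\kappa\mathbb Z.\tag{4.1}
$$
This removes a subset of $\mathcal U$ of measure at most $C\gamma$, uniformly in $\varepsilon$. Set
$$
N_{n+1}=N_n^{100\nu},\qquad\beta_n=1+2^{-n},\qquad\epsilon_n=\varepsilon e^{-N_n}.
$$
We take $N_0$ large in terms of $\gamma$, and then $\varepsilon$ small in terms of $\gamma$ and $N_0$. In Sections 4–6, the constants $C$ may depend on $\gamma$, but not on $n$, $N_0$ or $\varepsilon$. All exceptional sets below are projections of Borel sets, hence measurable.

We shall construct decreasing sets $\mathcal O_n\subset\Lambda_n\subset\mathcal U$ and approximate solutions $\xi_n(\lambda)$, $\lambda\in\Lambda_n$. The matrix of $\xi_n$ is denoted by $T_n$.

- For $n\le3$, let $\Lambda_n=\mathcal U$, with polydisc $\mathcal U^c$, and let $\xi_n=\xi_0$. Let $\mathcal O_n$ be the set of Diophantine $\lambda$ for which Lemma 3.3 holds with $M=N_3^4$.
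- For $n\ge4$, the set $\Lambda_n$ is the union of those half-open dyadic subcubes $Q$ of $\mathcal U$, of side $r_n\in(\frac12e^{-N_{n-2}},e^{-N_{n-2}}]$, that meet $\mathcal O_n$. For each of them we choose $\lambda_Q\in Q\cap\mathcal O_n$. We denote by $Q^c$ the complex polydisc of radius $3r_n$ about $\lambda_Q$.

The function $\xi_n$ is constructed separately for each cube.

**Definition 4.1.** An *$n$-parametrix* at a phase $z$ and a parameter $\lambda\in\Lambda_n$ is a matrix valued sequence $g$, supported in $|\ell|\le N_n$, such that
$$
\|g\|_0\le e^{N_n^{1/4}},\qquad\|T_n(z)g-\delta_0\|_0\le\frac18-\frac1{N_n}.
$$
The phase is *$n$-good* if an $n$-parametrix exists, and *$n$-bad* otherwise.

Because of the vanishing row, the phase $0$ is bad at every level.

**Proposition 4.2.** *The construction can be carried out so that $|\mathcal O_{n-1}\setminus\mathcal O_n|\le2/N_n$ and the following statements hold for all $n$.*

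**(A$_n$)** *On each polydisc, $\xi_n$ is an odd trigonometric polynomial of degree at most $2N_n^4$. It is holomorphic in $\lambda$, real for real $\lambda$, and satisfies*
$$
\|\mathcal F(\xi_n)\|_{\beta_n}\le\epsilon_n^{20},\qquad\|\xi_n-\xi_{n-1}\|_{\beta_{n-1}}\le\epsilon_{n-1}^{15}\quad(n\geq1).
$$

**(B$_n$)** *For every $\lambda\in\Lambda_n$ and every $k$, the set of $s$ for which $(s,k)$ is $n$-bad is covered by $N_n$ discs of radius $e^{-N_n^{1/8}}$.*

**(C$_n$)** *Let $k$ be arbitrary, and let $|\ell_i|\ge2N_n$. Consider the set of $\lambda\in\Lambda_n$ for which there exists $s$ with both $(s,k)$ and $(s,k)+\ell$ $n$-bad. It meets each line parallel to $e_i$ in a set of length at most $e^{-N_n^{1/8}}/|\ell_i|$.*

For $n\le3$, these statements follow from Lemma 2.5 and from Lemma 3.2 with $\eta=e^{-N_n^{1/5}}$.

We record two consequences of (A$_0$), …, (A$_n$). First, (3.3) gives
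$$
\|T_n-T_m\|_{\beta_{n-1}}\le\epsilon_m^{10}\qquad(m<n).\tag{4.2}
$$
In particular $\|T_n\|_1\le C$.

Second, $T_m$ has range at most $4N_m^4$. By Cauchy's estimate, its columns with $|\ell|\le N_m$ are Lipschitz in $(s,\lambda)$ near each cube of $\Lambda_m$, with constant at most $e^{N_m^{1/4}}$. This gives the following property.

**Stability.** *Let $m\leq n$, and let $g$ be an $m$-parametrix at $(s,k)$ and $\lambda\in\Lambda_n$. If $s$ and $\lambda$ are moved by at most $e^{-N_m/2}$, with $\lambda$ staying in the polydisc of its cube, then*
$$
\|T_ng-\delta_0\|_0\le\frac18-\frac1{2N_m}.\tag{4.3}
$$

For $n>m$ and real parameters, $g$ is thus an $n$-parametrix at the new point. In particular, $m$-good phases are $n$-good. By (3.4), every bad phase has $|\sigma^+|<A/4$ or $|\sigma^-|<A/4$.

From now on, $n\ge4$ and Proposition 4.2 is assumed at all lower levels. We define $\mathcal O_n$ as the set of $\lambda\in\mathcal O_{n-1}$ satisfying two conditions:

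- **(E1)** If $|k|\le2e^{N_{n-4}}$ and $2\nu N_{n-3}\le|\ell|\le N_n^4$, there is no $s$ for which both $(s,k)$ and $(s,k)+\ell$ are $(n-3)$-bad.
- **(E2)** The conclusion of Lemma 5.2 below holds with $N=N_n$ and $J=N_{n-3}$.

Lemma 5.2 does not depend on the induction. By that lemma and (C$_{n-3}$), the measure removed is at most
$$
Ce^{dN_{n-4}}N_n^{4\nu}e^{-N_{n-3}^{1/8}}+1/N_n\le2/N_n .
$$

### 4.2. Banach Fixed Point Argument: Proof of (A$_n$)

If $N_n\le\log(1/\varepsilon)$, take $\xi_n=\xi_0$. This suffices because $\varepsilon^{40}\le\epsilon_n^{20}$. So assume $N_n>\log(1/\varepsilon)$. For small $\varepsilon$, the number $N_{n-3}$ then exceeds any constant depending only on $N_0$ and $\gamma$.

Fix a cube $Q$ of $\Lambda_n$. We use the norm $\|\cdot\|_{\beta_{n-1}}$, and write $S_n$ for the truncation to $|\ell|\le N_n^4$.

**Step 1: A right inverse.** Let $0\le m\le n-3$ and $N_{m+2}^4<|\ell|\le N_{m+3}^4$. Since $0$ is $m$-bad, condition (E1) at level $m+3$ shows that $0+\ell$ is $m$-good at $\lambda_Q$. Using real $m$-parametrices in formula (3.5), we extend the matrix $G_0$ at $\lambda_Q$ to a matrix $G$ acting on odd solenoidal fields of degree at most $N_n^4$.

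The parametrix at $\ell$ and its error for $T_m$ are supported within distance $5N_m^4$ of $\ell$. Since $|\ell|>N_{m+2}^4$, the weight of our norm varies by a factor at most $2$ on that set. By Lemma 3.3, (4.2) and (4.3), we obtain throughout $Q^c$
$$
\|Gf\|\le e^{N_{n-3}}\|f\|,\qquad\|T_{n-1}(0)Gf-f\|\le\tfrac12\|f\|.
$$
Hence $S_nT_{n-1}(0)G$ is invertible. By (3.2), this gives a right inverse of $S_n\mathcal L$ on odd solenoidal fields, where $\mathcal L$ is taken at $\xi_{n-1}$.

Now let $f=(f_1,f_2)$ have degree at most $N_n^4$. Suppose that $f_1$ is odd and solenoidal, and that $f_2$ is even with no modes $k(\ell)=0$. Let $w_2$ be the gradient field with $\operatorname{div}w_2=f_2$. Then solve $S_n\mathcal Lw_1=f_1-S_n\mathcal Lw_2$ with $w_1$ solenoidal.

The map $\mathcal If=w_1+w_2$ is a right inverse of $S_n(\mathcal L,\operatorname{div})$. It is holomorphic in $\lambda$, and its norm is at most $\varepsilon^{-4}e^{N_{n-2}}$. Also $\deg\mathcal If\le N_n^4+N_{n-3}$.

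**Step 2: Contraction.** Put $\xi_n=\xi_{n-1}+F\mathcal If$, where $F=I+\nabla\xi_{n-1}$. By (2.1), the equation $S_n\mathcal F(\xi_n)=0$ reads
$$
f=-S_n\Big[\mathcal F(\xi_{n-1})+\big(0,\ \operatorname{div}((\det F-1)\mathcal If)\big)+\mathcal N(F\mathcal If)\Big].
$$
Here $\mathcal N$ collects the terms of order at least two in the expansion of the differential polynomial $\mathcal F$.

Each derivative costs a factor at most $CN_n^4$. So on the ball $\|f\|\le2\epsilon_{n-1}^{20}$, the right-hand side has Lipschitz constant at most
$$N_n^C\,\varepsilon^{-8}e^{2N_{n-2}}\epsilon_{n-1}^{20}<1/2 .$$
It therefore has a unique fixed point in this ball. The fixed point is holomorphic in $\lambda$ and real for real $\lambda$, and it gives $\|\xi_n-\xi_{n-1}\|\le\epsilon_{n-1}^{15}$.

Finally, $\mathcal F(\xi_n)$ has only modes of length greater than $N_n^4$. Thus
$$
\|\mathcal F(\xi_n)\|_{\beta_n}\le N_n^Ce^{-2^{-n}N_n^2}\le e^{-40N_n}\le\epsilon_n^{20}.
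$$
This proves (A$_n$).

## 5. Counting Bad Sites

### 5.1. The Counting Theorem

**Theorem 5.1.** *Let $\lambda\in\mathcal O_n$. For every phase $z$, at most $N_{n-2}$ of the phases $z+\ell$ with $|\ell|\le N_n$ are $(n-3)$-bad.*

Throughout this section we write
$$m=n-4,\qquad N=N_n,\qquad J=N_{n-3}.$$
Thus $J$ is a fixed positive power of $N$. For $z=(s,k)$, put $j_\ell=B\cdot(k+k(\ell))$.

Let $\mathcal P$ be the class of functions $P(\sigma,y)$ that are monic polynomials of degree $d$ in $\sigma$, have coefficients holomorphic in $|y|<J^{-1/2}$, and have all their roots in $|\sigma|\le1$.

### 5.2. An Arithmetic Lemma

**Lemma 5.2.** *There is an exponent $b=b(\nu,d)\geq1$ with the following property. If $N$ is large, independently of $\varepsilon$, then all Diophantine $\lambda\in\mathcal U$ outside a set of measure $1/N$ satisfy*
$$
\#\big\{|\ell|\le N:\ |j_\ell|\ge J,\ \ |P(\sigma^\pm_\ell,1/j_\ell)|\le N^{-b}\big\}\le J
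$$
*for every $P\in\mathcal P$, every phase $z$ and both signs.*

*Proof.* **Step 1: Reductions.** Fix a sign and omit it from the notation. After a translation, we may assume that $\ell=0$ belongs to the set, provided that we count sites with $|\ell|\le2N$. Then $\sigma:=\sigma_0$ satisfies $|\sigma|\le2$. Denote the set by $\mathcal S_b$.

Let $b\ge b_0:=d(\tau+1)$. For $\ell\in\mathcal S_b$, the number $\sigma_\ell$ lies within $N^{-\tau-1}$ of a root of $P(\cdot,1/j_\ell)$. By (4.1),
$$
\text{at most }d\text{ elements of }\mathcal S_b\text{ share the same value of }j_\ell.\tag{5.1}
$$
If $|j_0|\ge N^{b_0+2}$, then $P(\sigma_\ell,1/j_\ell)$ differs from $P(\sigma_\ell,0)$ by at most $N^{-b_0}$. The same argument then gives $\#\mathcal S_b\le d$.

We may therefore fix one of the $O(N^{b_0+2})$ remaining values of $j_0$. We also restrict $\lambda$ to a line $\lambda_0+t\mathbf j$. On this line,
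$$
\sigma_\ell=\sigma+c_\ell+t(j_\ell-j_0),
$$
with $c_\ell$ independent of $t$. The set $\mathcal S_b$ now depends on the *datum* $\mathsf D=(t,\sigma,P)$. It suffices to prove $\#\mathcal S_b\le J$ for all Diophantine $t$ outside a set of length $CN^{-b_0-5}$.

**Step 2: Common sites determine $t$.** Let $r$ be a large integer, and let $b$ be large in terms of $r$. Suppose that $\mathcal S_b(\mathsf D)\cap\mathcal S_b(\tilde{\mathsf D})$ contains $r$ sites with distinct $j_\ell$. We claim that
$$
|t-\tilde t|\le J^{-r/27}.\tag{5.2}
$$
Let $\mu(y)$ and $\tilde\mu(y)$ run over the roots of $P$ and $\tilde P$, and set
$$
\mathcal R(y)=\prod_{\mu,\tilde\mu}\Big(t-\tilde t+y\big[\sigma-\tilde\sigma-(t-\tilde t)j_0-\mu(y)+\tilde\mu(y)\big]\Big).
$$
This function is holomorphic and bounded by $N^C$ on $|y|<J^{-1/2}$, and $\mathcal R(0)=(t-\tilde t)^{d^2}$.

At $y=1/j_\ell$, its factors equal $y[(\sigma_\ell-\mu)-(\tilde\sigma_\ell-\tilde\mu)]$. So $|\mathcal R|\le2N^{-b/d}$ at $r$ points $y_1,\dots,y_r$. These points have modulus at most $1/J$ and mutual distances at least $N^{-C}$.

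Subtract from $\mathcal R$ its Lagrange interpolation polynomial at these points, divide by $\prod(y-y_i)$, and apply the maximum principle. This gives
$$
|t-\tilde t|^{d^2}\le N^C(2J^{-1/2})^r+N^{Cr-b/d}\le J^{-r/3},
$$
where $C$ does not depend on $r$ or $b$. Since $d\le3$, the claim follows.

**Step 3: Improving the count.** Suppose that $M\ge J$, and that $\#\mathcal S_b\le M$ for all data with $t$ outside a set $\mathsf E$ that contains the non-Diophantine values. We show that, for some larger exponent $\tilde b$, we have $\#\mathcal S_{\tilde b}\le MJ^{-1/30}$ after removing a further set of length at most $N^{-b_0-5}$.

For $|y|\le1/J$, a bounded number of Taylor coefficients determine $P$ to precision $N^{-b-1}$. Hence the data can be split into $N^{C_b}$ cells such that
$$\mathcal S_{b+1}(\mathsf D)\subset\mathcal S_b(\tilde{\mathsf D})\quad\text{whenever }\mathsf D,\tilde{\mathsf D}\text{ lie in the same cell.}$$
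Consider a cell containing a datum with $t\notin\mathsf E$. All sets $\mathcal S_{\tilde b}$ of this cell are then contained in a single set $\mathcal W$ of at most $M$ sites.

By (5.2), we can attach an interval of length $2J^{-r/27}$ to each $r$-tuple of $\mathcal W$ with distinct $j_\ell$. This interval contains the value $t$ of every datum whose set $\mathcal S_{\tilde b}$ includes the tuple. There are at most $M^r$ such intervals.

Suppose a datum of the cell has $t\notin\mathsf E$ and $\#\mathcal S_{\tilde b}>MJ^{-1/30}$. By (5.1), its value $t$ lies in at least $(MJ^{-1/30}/2)^r$ of the intervals. By Chebyshev's inequality, summed over the cells, such values of $t$ form a set of length at most
$$
N^{C_b}\,2^{r+1}J^{r/30-r/27}.
$$
We choose $r$ so that this is at most $N^{-b_0-5}$, and then $\tilde b$ as in Step 2.

Starting from $b=b_0$ and the trivial bound $M=(5N)^\nu$, a bounded number of such improvements gives $\#\mathcal S_b\le J$. ∎

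### 5.3. Reduction at High Frequency

**Lemma 5.3.** *Let $b$ be the exponent of Lemma 5.2. Let $\lambda\in\Lambda_m$ be Diophantine, and let $|k|>e^{N_m}$. There are $P_\pm\in\mathcal P$ with the following property. If $|\ell|\le N$, $|j_\ell|\ge J$ and $(s,k)+\ell$ is $m$-bad, then*
$$|P_\pm(\sigma_\ell^\pm,1/j_\ell)|\le N^{-b}$$
*for one of the two signs.*

*Proof.* Translate the bad site to the origin. By symmetry, we may assume that $\sigma:=\sigma_0^+$ satisfies $|\sigma|<A/4$. Put
$$y=1/j_0,\qquad\alpha=-i\varepsilon^{-2}D_+,\qquad\Pi=\Pi_k,$$
where $k$ is the vector in the statement. As Fourier multipliers,
$$\sigma^+=\alpha+\sigma,\qquad\varepsilon^2\sigma^-=-2/y+\varepsilon^2\sigma-iD_-.$$
Let $\bar L$ be the operator (3.1) for $\xi_m$, with every projection replaced by $\Pi$. By the definition of $E_+$,
$$
\bar L=\sigma^-\big[(I-\Pi)\sigma^++\Pi F^{\mathsf T}\sigma^+F\Pi\big]+\sigma^+\Pi E_-\Pi .
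$$
Below, $O(\varepsilon^r)$ for a function refers to every $C^q$ norm. These bounds are uniform in $m$, because $\|\xi_m-\xi_0\|_1\le\varepsilon^{15}$.

**Step 1: Reducing the transport operator.** Set
$$
\mathsf S=(I+\Pi H\Pi)^{-1/2},\qquad\Xi=F\Pi\mathsf S,\qquad\mathcal A=\Xi^{\mathsf T}D_+\Xi .
$$
Since $\Xi^{\mathsf T}\Xi=\Pi$, the values of $\mathcal A$ are antisymmetric maps of $k^\perp$. They commute with one another, because $\dim k^\perp\le2$. The function $\mathcal A$ is odd, so (4.1) allows us to define
$$\chi=D_+^{-1}\mathcal A,\qquad U=\mathsf Se^{-\chi}.$$
Then
$$
U^{\mathsf T}\big[(I-\Pi)\sigma^++\Pi F^{\mathsf T}\sigma^+F\Pi\big]U=\sigma^+.\tag{5.3}
$$

We claim that $U=I+O(\varepsilon)$, although $D_+^{-1}$ can cost a factor $\varepsilon^{-2}$. Write $\Xi=\Pi+\varepsilon\Xi_1+O(\varepsilon^2)$, where $\Xi_1$ has only modes of length one. Then
$$
\mathcal A=D_+(\Pi\Xi-\Pi)+\varepsilon^2\,\Xi_1^{\mathsf T}\bar D_+\Xi_1+O(\varepsilon^3).
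$$
Every nonzero mode $h$ of the middle term has $h''\ne0$ and $|h|\le2$. The multiplier $D_+^{-1}$ is bounded on these modes by (N1). This proves the claim.

By (5.3),
$$
\mathcal H:=-\tfrac12\varepsilon^2y\,U^{\mathsf T}\bar LU=\alpha+\sigma+y\mathsf V,
$$
where
$$
-2\mathsf V=U^{\mathsf T}(\varepsilon^2\sigma-iD_-)U^{-\mathsf T}(\alpha+\sigma)+U^{\mathsf T}(\alpha+\sigma)\,\Pi\,\varepsilon^2E_-\Pi U .
$$
Let $X_q^\pm$ be the space of sequences with norm
$$\sum_h(1+|\alpha_h|)^{\pm1/2}(1+|h|)^q|w(h)|,$$
where $\alpha_h$ is the symbol of $\alpha$. A shift by $h$ changes the first weight by a factor at most $C\varepsilon^{-1}(1+|h|)$. So multiplication by an $O(\varepsilon)$ function is uniformly bounded on these spaces. Hence $\mathsf V:X_{q+1}^+\to X_q^-$ is bounded uniformly in $\varepsilon$.

Define $\alpha^{-1}$ to be zero on the mode $0$. By (4.1), the map $\alpha^{-1}:X_{q+\tau}^-\to X_q^+$ is uniformly bounded too.

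**Step 2: The polynomial.** Fix an integer $r$, independent of $n$, such that $N^bJ^{-r/2}\le J^{-1/2}$. Put
$$
\mathsf W=\sigma+y\mathsf V,\qquad\Phi=\sum_{0\le i<r}(-\alpha^{-1}\mathsf W)^i\delta_0,\qquad\mathsf M(\sigma,y)=(\mathsf W\Phi)(0).
$$
The sum telescopes when $\mathcal H=\alpha+\mathsf W$ is applied, and
$$
\mathcal H\Phi=\delta_0\,\mathsf M+O\big((|\sigma|+|y|)^r\big)\quad\text{in }X_0^- .\tag{5.4}
$$
The $d\times d$ matrix $\mathsf M$ is a polynomial in $(\sigma,y)$ with bounded degree and bounded coefficients. It satisfies $\mathsf M(\sigma,0)=\sigma I$. Its coefficients depend on $\Pi$, $\lambda$ and $\xi_m$, but not on $s$ or on the bad site.

By Rouché's theorem, for $|y|<J^{-1/2}$ the function $\det\mathsf M(\cdot,y)$ has exactly $d$ zeros in $|\sigma|\le2$, and they all lie in $|\sigma|\le1$. Let $P_+\in\mathcal P$ be the monic polynomial with these zeros. The minimum principle gives $|\det\mathsf M|\ge|P_+|/C$ for $|\sigma|\le2$.

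**Step 3: The parametrix.** Assume that $|P_+(\sigma,y)|>N^{-b}$. We show that the site is then $m$-good, which is a contradiction.

Take $w=\sigma^{-1}\delta_0$ if $|\sigma|\ge J^{-1/2}$, and $w=\Phi\mathsf M^{-1}$ otherwise. Using $|y|\le1/J$ and (5.4), we find in both cases
$$
\|w\|_{X_q^+}\le C_qN^b\quad\text{for all }q,\qquad\|\mathcal Hw-\delta_0\|_{X_0^-}\le CJ^{-1/2}.
$$
Let $\tilde w$ be the truncation of $Uw$ to $|h|\le N_m$. Since $N$ is a fixed power of $N_m$, choosing $q$ large makes the truncation error at most $CJ^{-1/2}$ in $X_1^+$. Also $U^{-\mathsf T}\delta_0=\delta_0+O(\varepsilon)$ in $X_0^-$. Hence
$$
\big\|-\tfrac12\varepsilon^2y\,\bar L\tilde w-\delta_0\big\|_{X_0^-}\le C(\varepsilon+J^{-1/2}).
$$
Only sites with $|h|\le5N_m^4\ll J$ occur here. On them, $|\rho_h|$ is comparable to $(\varepsilon^2|y|)^{-1/2}(1+|\alpha_h|)^{1/2}$. Therefore $g=-\frac12\varepsilon^2y\,\rho_0\,\rho\,\tilde w$ satisfies
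$$
\|g\|_0\le CN^b,\qquad\|\rho^{-1}\bar L\rho^{-1}g-\delta_0\|_0\le C(\varepsilon+J^{-1/2}).
$$
On the same sites, the true projections differ from $\Pi$ by at most $CNe^{-N_m}$. By the last assertion of Lemma 3.1 and the proof of (3.3), restoring them adds an error of at most $CN^{b+1}e^{-N_m}$. So $g$ is an $m$-parametrix. ∎

### 5.4. Proof of Theorem 5.1

Let $z=(s,k)$. If $|k|\le e^{N_m}$, condition (E1) shows that any two bad sites are at distance less than $2\nu J$. So there are at most $CJ^\nu$ of them.

Now let $|k|>e^{N_m}$. Every $(m+1)$-bad phase is $m$-bad. By Lemma 5.3 and (E2), at most $2J$ bad sites have $|j_\ell|\ge J$.

There are at most $CJ$ other values of $j_\ell$. Fix one of them, and let $\tilde k$ be the wave vector of one site with this value. For any other such site $z+\ell=(s_\ell,k+k(\ell))$, the matrices at $z+\ell$ and at $(s_\ell,\tilde k)$ differ only in their projections. On the relevant columns, the difference has norm at most $CNe^{-N_m}$.

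Consequently, if $z+\ell$ is $(m+1)$-bad, then $(s_\ell,\tilde k)$ is $m$-bad. By (B$_m$), the number $s_\ell$ then lies in one of $N_m$ discs of radius $e^{-N_m^{1/8}}$. By (4.1), each of these discs contains at most one $s_\ell$.

In all cases the number of bad sites is at most $CJ^\nu+2J+CJN_m\le N_{n-2}$. ∎

## 6. Elimination of Resonances

### 6.1. Reduction to the Bad Sites

Put $\varrho=e^{-N_{n-3}}$.

**Lemma 6.1.** *Let $Q$ be a cube of $\Lambda_n$, and let $(s_0,k)$ be a phase with $|\operatorname{Im}s_0|\le A/4+1$. There exist a set $\mathcal B$ of at most $2N_{n-2}$ sites in $|\ell|\le N_n/2$, and a holomorphic map $\mathbf f$ from $\{|s-s_0|<\varrho\}\times Q^c$ into the unit ball of a Hermitian space, with the following properties for $\lambda\in Q$.*

1. *If $|\mathbf f(s,\lambda)|\ge e^{-N_n^{1/5}}$, then $(s,k)$ is $n$-good.*
2. *If $m\in\{n-2,n-1\}$ and all phases $(s,k)+\ell$ with $\ell\in\mathcal B$ are $m$-good, then $|\mathbf f(s,\lambda)|\ge e^{-N_m^2}$.*

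*Proof.* Apply Theorem 5.1 at $(s_0,k)$ and $\lambda_Q$. By the pigeonhole principle, there is $\bar N\in[N_n/4,N_n/2]$ such that no $(n-3)$-bad site satisfies $\big||\ell|-\bar N\big|\le N_n^{9/10}$. Define three sets:

- $\mathcal B$ consists of $0$ and the $(n-3)$-bad sites in the ball $|\ell|\le\bar N$;
- $\mathcal G$ is the rest of that ball;
- $\mathcal D$ is the $N_{n-1}$-neighborhood of $\mathcal B$.

Write $T=T_n(s,k)$ at the parameter $\lambda$, and let $1_{\mathcal B},1_{\mathcal G},1_{\mathcal D}$ be the coordinate projections. Let $G$ be the constant matrix whose columns at the sites of $\mathcal G$ are their translated $(n-3)$-parametrices, and whose other columns vanish.

Take $\beta=1/N_{n-2}$. The weight of $\|\cdot\|_\beta$ is close to one at distances up to $5N_{n-3}^4$. So (4.2) and (4.3) give, on the whole domain of $(s,\lambda)$,
$$
TG=1_{\mathcal G}-\mathsf r,\qquad\|\mathsf r\|_\beta\le1/4 .
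$$
Set
$$\tilde G=G(I-1_{\mathcal G}\mathsf r)^{-1}1_{\mathcal G},\qquad Y=I-T\tilde G.$$
A direct computation gives
$$
1_{\mathcal G}Y=0,\qquad Y1_{\mathcal B}=1_{\mathcal B},\qquad\|Y\|_\beta\le2 .
$$
Consider the rectangular matrix $S=1_{\mathcal B}YT1_{\mathcal D}$, with rows indexed by $\mathcal B$ and columns by $\mathcal D$. Let $\mathbf f$ be the vector of the maximal minors of $N_n^{-\nu}S$. By the Cauchy–Binet formula, $|\mathbf f|$ is the product of the $d\,\#\mathcal B$ singular values of $N_n^{-\nu}S$. Each of them is at most one.

*Proof of (1).* The smallest singular value is at least $|\mathbf f|$. So $Sw=\delta_0$ has a solution $w$, supported in $\mathcal D$, with $\|w\|_0\le N_n^Ce^{N_n^{1/5}}$. Let $g=(I-\tilde GT)w$. This sequence is supported in $|\ell|\le N_n$, has norm at most $e^{N_n^{1/4}}$, and satisfies
$$
Tg=YTw=\delta_0+1_{|\ell|>\bar N}\,YTw .
$$
The set $\mathcal D$ is at distance at least $N_n^{9/10}/2$ from $\{|\ell|>\bar N\}$. The last term therefore has norm at most $Ce^{-N_n^{2/5}}\|w\|_0$. So $g$ is an $n$-parametrix.

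*Proof of (2).* Let the columns of $G_*$ be the translated $m$-parametrices at the sites of $\mathcal B$. They are supported in $\mathcal D$, and $\|TG_*-1_{\mathcal B}\|_0\le1/8$. Hence $\|SG_*-1_{\mathcal B}\|_0\le1/4$. It follows that all singular values of $N_n^{-\nu}S$ are at least $e^{-2N_m^{1/4}}$. There are at most $2dN_{n-2}$ of them, which gives (2). ∎

### 6.2. Proof of (B$_n$)

For a cube $Q$ and a vector $k$, take the discs given by (B$_{n-2}$) at $\lambda_Q$, and discard those that contain no bad point. We call their centers the *centers of $(Q,k)$*. They satisfy $|\operatorname{Im}s_0|\le A/4+1$.

Suppose $(s,k)$ is $n$-bad at some $\lambda\in Q$. By (4.3), it is $(n-2)$-bad at $\lambda_Q$. Therefore
$$
|s-s_0|\le e^{-N_{n-2}^{1/8}}\ll\varrho\quad\text{for some center }s_0\text{ of }(Q,k).\tag{6.1}
$$

Fix $\lambda\in Q$ and a center $s_0$. Apply Lemma 6.1, and use the coordinate $\mu=16(s-s_0)/\varrho$. By (B$_{n-2}$), the values of $s$ for which some site of $\mathcal B$ is $(n-2)$-bad are covered by discs of total radius at most $2N_{n-2}^2e^{-N_{n-2}^{1/8}}$. This is much smaller than $\varrho$. By Lemma 6.1(2),
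$$
\max_{|\mu|\le1}|\mathbf f(\cdot,\lambda)|\ge e^{-N_{n-2}^2}.\tag{6.2}
$$
Apply Lemma A.1 to the component of $\mathbf f$ along a unit vector that attains this maximum. By Lemma 6.1(1), the $n$-bad points with $|\mu|\leq1$ are covered by $CN_{n-2}^2$ discs of radius
$$C\exp\big(-N_n^{1/5}/(CN_{n-2}^2)\big)\le e^{-N_n^{1/8}}.$$
There are at most $N_{n-2}$ centers, so (B$_n$) follows.

### 6.3. Proof of (C$_n$)

Fix $k$, $\ell$ and a line as in (C$_n$).

**Step 1: Localization.** The line meets at most $C/r_n$ cubes $Q$. Split each of the resulting segments into equal intervals $I$ of length comparable to $e^{-N_{n-2}^3}/|\ell_i|$.

Suppose both phases are $n$-bad at some $\lambda\in I$. By (6.1), there are centers $s_0$ of $(Q,k)$ and $\tilde s_0$ of $(Q,k+k(\ell))$ such that
$$
|s_0+\varepsilon^{-2}\omega\cdot\ell-\tilde s_0|\le2e^{-N_{n-2}^{1/8}}
$$
at that parameter. The function $\varepsilon^{-2}\omega\cdot\ell$ has slope $\ell_i$ on the line. Hence at most $e^{2N_{n-2}^3}$ triples $(I,s_0,\tilde s_0)$ need to be considered, however large $\ell$ is.

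Fix one triple. Let $(\mathcal B,\mathbf f)$ and $(\tilde{\mathcal B},\tilde{\mathbf f})$ be given by Lemma 6.1 for the two centers. Let $\mu$ be as above, and let $\zeta$ be the affine coordinate in which $I$ has endpoints $\pm1$. Define
$$
\mathbf F(\mu,\zeta)=\tfrac12\big(\mathbf f(s,\lambda),\ \tilde{\mathbf f}(s+\varepsilon^{-2}\omega\cdot\ell,\lambda)\big).
$$
This map is holomorphic and bounded by one for $|\mu|<8$ and $|\zeta|<e^{N_{n-2}^3/2}$. By Lemma 6.1(1), if both phases are $n$-bad, then $|\mathbf F|<e^{-N_n^{1/5}}$.

**Step 2: Elimination of $s$.** We apply Lemma A.2 with
$$h_1=2N_{n-2}^2,\qquad h_2=2N_{n-1}^2,\qquad t=N_n^{1/5}.$$
Hypothesis (a) follows from (6.2). Hypothesis (b) follows from Schwarz's lemma in $\zeta$.

To check (c), consider a pair formed by a site of $\mathcal B$ and a site of $\ell+\tilde{\mathcal B}$. Their $i$-th coordinates differ by at least $|\ell_i|/2\ge2N_{n-1}$. By (C$_{n-1}$), the parameters for which both members of some such pair are $(n-1)$-bad, for some $s$, form a set of length at most
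$$
8N_{n-2}^2\,e^{-N_{n-1}^{1/8}}/|\ell_i|<|I| .
$$
Choose $\zeta_*$ in $I$ outside this set. At $\zeta_*$, for each $s$, either all sites of $\mathcal B$ or all sites of $\ell+\tilde{\mathcal B}$ are $(n-1)$-good. Lemma 6.1(2) gives $|\mathbf F(\cdot,\zeta_*)|\ge e^{-h_2}$, which is (c).

By Lemma A.2, the triple contributes a set of length at most $|I|\,e^{-N_n^{1/6}}$. Summing over the triples proves (C$_n$). This completes the proof of Proposition 4.2. ∎

## 7. Proof of Theorem 1.1

**Step 1: Convergence.** Let $K\in\mathcal K$ be as fixed in Section 3, and let $\lambda\in\bigcap_n\mathcal O_n$. By (A$_n$), the sequence $\xi_n(\lambda)$ converges in $\|\cdot\|_1$, hence in $C^\infty$. Its limit $\xi$ is real and satisfies
$$\mathcal F(\xi)=0,\qquad\|\xi-\xi_0\|_1\le\varepsilon^{15}.$$
Lemma 2.1 gives a solution of (1.1). The expansion (1.4) follows from $\xi=\varepsilon\sum a_i\sin\theta_i+O(\varepsilon^2)$, with constants independent of $\gamma$ and $N_0$. By (4.1), we have $|\omega\cdot\ell|\ge\varepsilon^2\gamma|\ell|^{-\tau}$ for all $\ell\neq0$.

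**Step 2: Measure estimate.** By (4.1), Lemma 3.3 and Proposition 4.2,
$$
\Big|\mathcal U\setminus\bigcap_n\mathcal O_n\Big|\le C\gamma+\sum_{n\ge4}\frac2{N_n}.
$$
Here $C$ is independent of $\gamma$. The right-hand side can be made arbitrarily small by the choice of $\gamma$ and $N_0$, and the construction then works for all small $\varepsilon$. Letting $\gamma\to0$ and $N_0\to\infty$ slowly as $\varepsilon\to0$, we obtain the sets $\mathfrak O_\varepsilon$.

**Step 3: The cone of wave vectors.** Let $\mathfrak K$ be the union of all positive dilates of the open sets $\mathcal K$, as $K_*$ ranges over the full measure set of Lemma 2.3. This is an open cone of full measure.

Let $K\in\mathfrak K$ have integer entries. Then $\kappa K$ belongs to one of the sets $\mathcal K$ for some $\kappa>0$, and its vectors lie in $\kappa\mathbb Z^d$. So Steps 1 and 2 apply to $\kappa K$.

The system (1.1) is invariant under $(t,x)\mapsto(t/\kappa,x/\kappa)$. This change divides wave vectors and frequencies by $\kappa$. If the amplitudes are multiplied by $\kappa$, it also preserves (1.3) and (1.4). We obtain the required solutions on $\mathbb T^d$. ∎

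## Appendix A. Two Lemmas on Holomorphic Functions

The first lemma is a standard form of Cartan's estimate. All constants in this appendix are absolute.

**Lemma A.1.** *Let $f$ be holomorphic on $|\mu|<8$, with $|f|\le1$ and $\max_{|\mu|\le1}|f|\ge e^{-h}$, where $h\ge1$. Then $f$ has at most $Ch$ zeros in $|\mu|\le4$. If $|\mu|\le3$ and $\mu$ is at distance at least $\eta\in(0,1]$ from these zeros, then*
$$|f(\mu)|\ge(\eta/C)^{Ch}.$$

*Proof.* Jensen's formula bounds the number of zeros. Divide $f$ by their Blaschke product for the disc $|\mu|<8$. The quotient is bounded by one and has no zeros in $|\mu|\le4$. Harnack's inequality, applied to minus the logarithm of its modulus, bounds it below by $e^{-Ch}$ on $|\mu|\le3$. ∎

**Lemma A.2.** *Let $\mathbf F(\mu,\zeta)$ be a holomorphic map from $\{|\mu|<8,\ |\zeta|<8\}$ into the unit ball of a Hermitian space. Let $h_2\ge h_1$ be large, and let $t\ge h_1^2h_2^2$. Assume that:*

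- *(a) $\max_{|\mu|\le1}|\mathbf F(\mu,0)|\ge e^{-h_1}$;*
- *(b) $|\mathbf F(\mu,\zeta)-\mathbf F(\mu,0)|\le e^{-h_1^{5/4}}$ everywhere;*
- *(c) there is $|\zeta_*|\le1$ such that $|\mathbf F(\mu,\zeta_*)|\ge e^{-h_2}$ for all $\mu$.*

*Then the set of $|\zeta|\le1$ with $\min_{|\mu|\le1}|\mathbf F(\mu,\zeta)|<e^{-t}$ is covered by $Ch_1h_2$ discs of radius $C\exp\big(-t/(Ch_1^2h_2)\big)$.*

*Proof.* Let $f$ be the component of $\mathbf F$ along a unit vector that attains the maximum in (a). By Lemma A.1, there is a circle centered at $0$, of radius between $2$ and $3$, on which $|f(\cdot,0)|\ge e^{-Ch_1\log h_1}$. By (b), $f(\cdot,\zeta)$ does not vanish on this circle for any $\zeta$. So it has a constant number $D\le Ch_1$ of zeros $\mu_\alpha(\zeta)$ inside the circle.

By (c), the $D$ vectors $\mathbf F(\mu_\alpha(\zeta_*),\zeta_*)$ have norm at least $e^{-h_2}$. Let $c$ be a uniformly distributed unit vector in their span. For a unit vector $v$ in this span, the probability that $|\langle v,c\rangle|<\eta$ is at most $D\eta^2$. Hence some $c$ has scalar product of modulus at least $e^{-h_2}/(2D)$ with each of the $D$ vectors. The function
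$$
\mathcal R(\zeta)=\prod_\alpha\big\langle\mathbf F(\mu_\alpha(\zeta),\zeta),\,c\big\rangle
$$
is holomorphic and bounded by one, and $|\mathcal R(\zeta_*)|\ge e^{-Ch_1h_2}$.

Now suppose that $|\mathbf F(\mu,\zeta)|<e^{-t}$ for some $|\mu|\le1$. By Lemma A.1 applied to $f(\cdot,\zeta)$, the point $\mu$ lies within $Ce^{-t/(Ch_1)}$ of some $\mu_\alpha(\zeta)$. Cauchy's estimate then gives $|\mathcal R(\zeta)|\le Ce^{-t/(Ch_1)}$. Applying Lemma A.1 to $\mathcal R$ finishes the proof. ∎

## References

[1] T. Alazard and C. Shao. Paracomposition operators and paradifferential reducibility. arXiv preprint, October 2024.

[2] P. Baldi and R. Montalto. Quasi-periodic incompressible Euler flows in 3D. *Adv. Math.* 384 (2021).

[3] C. Bardos, C. Sulem and P.-L. Sulem. Longtime dynamics of a conductive fluid in the presence of a strong magnetic field. *Trans. Amer. Math. Soc.* 305 (1988).

[4] M. Berti and P. Bolle. Quasi-periodic solutions with Sobolev regularity of NLS on $\mathbb T^d$ with a multiplicative potential. *J. Eur. Math. Soc.* 15 (2013).

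[5] E. Bombieri and J. Pila. The number of integral points on arcs and ovals. *Duke Math. J.* 59 (1989).

[6] J. Bourgain. *Green's Function Estimates for Lattice Schrödinger Operators and Applications.* Princeton University Press, 2005.

[7] J. Bourgain, M. Goldstein and W. Schlag. Anderson localization for Schrödinger operators on $\mathbb Z^2$ with quasi-periodic potential. *Acta Math.* 188 (2002).

[8] G. Ciampa, R. Montalto and S. Terracina. Large amplitude traveling waves for the non-resistive MHD system. arXiv:2401.17943.

[9] N. Crouseilles and E. Faou. Quasi-periodic solutions of the 2D Euler equation. *Asymptot. Anal.* 81 (2013).

[10] A. Enciso, D. Peralta-Salas and F. Torres de Lizaur. Quasi-periodic solutions to the incompressible Euler equations in dimensions two and higher. *J. Differential Equations* 354 (2023).

[11] R. Feola, R. Montalto and S. Terracina. Time quasi-periodic three-dimensional traveling gravity water waves. arXiv:2509.10318.

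[12] J. Geng and G. Zhou. Quasi-periodic traveling waves for the quasi-geostrophic equation on the $\beta$-plane. arXiv:2612.16460.

[13] M. Goldstein and W. Schlag. On resonances and the formation of gaps in the spectrum of quasi-periodic Schrödinger equations. *Ann. of Math.* 173 (2011).

[14] M. Goldstein, W. Schlag and M. Voda. On localization and the spectrum of multi-frequency quasi-periodic operators. arXiv:1610.00380.

[15] L.-B. He, L. Xu and P. Yu. On global dynamics of three dimensional magnetohydrodynamics: nonlinear stability of Alfvén waves. *Ann. PDE* 4 (2018).

[16] G. G. Howes and K. D. Nielson. Alfvén wave collisions, the fundamental building block of plasma turbulence. I. Asymptotic solution. *Phys. Plasmas* 20 (2013).

[17] W. Liu. Quantitative inductive estimates for Green's functions of non-self-adjoint matrices. arXiv:2007.00578.

[18] W. A. Newcomb. Lagrangian and Hamiltonian methods in magnetohydrodynamics. *Nuclear Fusion*, Supplement, Part 2 (1962).

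[19] W.-M. Wang. Energy supercritical nonlinear Schrödinger equations: quasiperiodic solutions. *Duke Math. J.* 165 (2016).

[20] Z. You and X. Yuan. Quasi-periodic dynamics for multi-dimensional quasi-linear Schrödinger equations via resonant mode control. arXiv:2601.13611.
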